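\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fL}{\mathfrak L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\title[Self-avoiding walks with site repulsion]{Convergence of ``true'' self-avoiding walks with subexponential site repulsion to a time change of the true self-repelling motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

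\begin{document}

\begin{abstract}
We consider the discrete-time nearest neighbor walk on $\Z$, started from zero local time, which steps to a site visited $\ell$ times with probability proportional to $\exp(-a\ell^\kappa)$. For all $a>0$ and $0<\kappa<1/4$ we prove that the walk is recurrent and that, under scaling by $n^{(1+\kappa)/(2+\kappa)}$, it converges in the Skorokhod topology to an explicit time change of the true self-repelling motion. Because the repulsion is by sites and not by bonds, the local times are not a Markov chain in the space variable. We nevertheless prove a joint Ray--Knight theorem for them. The proof combines a comparison principle for a checkerboard order, a bound on the speed at which information spreads through the walker's stacks of instructions, and an exact martingale recursion for weighted edge crossings. The exponential case $\kappa=1$ remains open.
\end{abstract}

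\maketitle

\section{Introduction and the main result}

\subsection{Introduction}
Most scaling limits of one-dimensional self-interacting walks rest on one structural fact. If the walker's choice at a site depends only on its earlier choices at that site, then the numbers of crossings of successive edges, read at an inverse local time, form a Markov chain. T\'oth \cite{T94,T95,T96} used this to prove generalized Ray--Knight theorems for walks with bond repulsion. Kosygina, Mountford and Peterson \cite{KMP22} turned Ray--Knight theorems into a functional limit theorem for excited walks with markovian cookie stacks, and asked how far such an approach can go. A single Ray--Knight curve does not determine the limit \cite{KMP23}, but the joint law of the curves does. This has led to functional limit theorems for the ``true'' self-avoiding walk with bond repulsion \cite{KP25} and for polynomially self-repelling walks \cite{KMMP26,Yu26}.

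The model that started the subject does not have this structure. In the walk of Amit, Parisi and Peliti \cite{APP83} the repulsion is by \emph{sites}, so the choice at $x$ depends on choices made at $x-1$ and $x+1$. Bond repulsion was introduced to avoid this difficulty. T\'oth and Vet\H o \cite{TV11} treated a continuous-time walk with site repulsion in which the Markov property reappears. For the discrete-time walk on $\Z$ we know of no scaling limit in the literature. In this paper we obtain one for a family of superdiffusive walks, with no Markov chain of local times and no invariant measure at our disposal.

\subsection{Walks with site repulsion}
Fix $a,\kappa>0$ and put $W(h)=ah^\kappa$. Let $X_0=0$, $\ell_t(x)=\#\{0\le s\le t:X_s=x\}$, and
\begin{equation}\label{model}
\P(X_{t+1}=X_t\pm1\mid X_0,\dots,X_t)=\frac{e^{-W(\ell_t(X_t\pm1))}}{e^{-W(\ell_t(X_t+1))}+e^{-W(\ell_t(X_t-1))}}.
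\end{equation}
The case $\kappa=1$ is the walk of \cite{APP83}, and general $\kappa$ was considered in the physics literature in \cite{O85}. For the bond version, T\'oth \cite{T94} found the scaling exponent $(1+\kappa)/(2+\kappa)$.

\subsection{Main results}
Let $\fX$ be the true self-repelling motion (TSRM) of T\'oth and Werner. We use the following facts from \cite{TW98}; they are also collected in \cite[Section 2.1]{KP25}. The process $\fX$ is continuous and self-similar with index $2/3$. It has a jointly continuous occupation density $\fL(t,y)$, nondecreasing in $t$. For $p=(x,z)\in\R\times(0,\infty)$ the time $\ft_p=\inf\{t:\fL(t,x)>z\}$ is a.s.\ finite, and $\fX(\ft_p)=x$. For finitely many points $p$, the curves $(\fL(\ft_p,y))_{y\ge x}$ are standard Brownian motions started from these points. They are reflected at $0$ while $y<0$, absorbed at $0$ when $y\ge0$, independent until they meet, and equal afterwards.

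The function
\[
\mathfrak C(t)=\int_\R\fL(t,y)^{2/(1+\kappa)}\,dy
\]
is a continuous increasing bijection of $[0,\infty)$. Define $\fX_\kappa=\fX\circ\mathfrak C^{-1}$ and $c_0=4a\kappa/(1+\kappa)^2$.

\begin{thm}\label{main}
Let $a>0$ and $0<\kappa<1/4$. Then the walk \eqref{model} a.s.\ visits every site infinitely often, and in the Skorokhod $J_1$ topology
\[
\left\{\frac{X_{\lfloor nt\rfloor}}{c_0^{1/(2+\kappa)}\,n^{(1+\kappa)/(2+\kappa)}}\right\}_{t\ge0}\underset{n\to\infty}{\Longrightarrow}\{\fX_\kappa(t)\}_{t\ge0}.
\]
\end{thm}

The main step is a joint Ray--Knight theorem. Let $\tau(x,h)$ be the time of the $h$-th visit to $x$, and let $[u]$ denote $u$ rounded towards zero. For large real $H$ and $p=(x,z)$ put
\[
N=c_0H^{1+\kappa},\qquad \tau_p=\tau\big([xN],\lceil z^{2/(1+\kappa)}H\rceil\big).
\]

\begin{thm}\label{RK}
Let $a>0$ and $0<\kappa<1/4$. For any finite set of points $p=(x,z)\in\R\times(0,\infty)$, the curves
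\[
\big(\ell_{\tau_p}([yN])/H\big)^{(1+\kappa)/2},\qquad y\ge x,
\]
converge jointly in law as $H\to\infty$, for locally uniform convergence, to $(\fL(\ft_p,y))_{y\ge x}$.
\end{thm}

\begin{rem}
We do not treat $1/4\le\kappa\le1$. In particular, the conjectured convergence of the walk of \cite{APP83} to the TSRM is not proved here. In the coordinate $Z$ in which the curves are Brownian, a residual drift of order $1/Z$ would change the limit, much as the parameters $\theta^\pm$ do in \cite{KMP22}. Our bound on this drift is $Z^{-1-\alpha}\log H$, where
\[
\alpha=(1-4\kappa)/(1+\kappa).
\]
This is why we need $\kappa<1/4$.
\end{rem}

\subsection{Ideas of the proof}
The walk \eqref{model} crosses an edge with probability inversely proportional to a resistance which grows at each visit to either endpoint. If each crossing is weighted by the current resistance, the total weight satisfies an exact recursion in the space variable. The noise in this recursion is a martingale in the \emph{time} of the walk. Inverse-weight martingales of this kind are familiar from vertex-reinforced walks \cite{Ta04,S14}.

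The noise at $x$ is centered given the random instructions stored to the left of $x$, but it also depends on those to the right. We show that this dependence has short range. We then expand in a few nested spatial windows, in the spirit of Gordin's martingale approximation \cite{G69}. The leading error terms vanish because martingales attached to different sites never jump together.

All of this needs a bound on the gradient of the local time. The difficulty here is that adding $(-1)^x$ to the profile has no first-order effect on \eqref{model}, so this mode feels no restoring force. We show that it approximately solves a heat equation. The first visits to each site, when the linearization is not yet valid, are handled by a comparison principle. Monotone couplings for vertex-reinforced walks appear in \cite{Ta04,BSS14}; for repulsion the preserved order alternates from site to site.

The passage from Theorem \ref{RK} to Theorem \ref{main} follows the strategy of \cite{KP25,KMMP26}. As in those papers, one must know that discrete curves merge exactly. We prove this with the same martingales.

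\subsection{Outline of the paper}
Section \ref{sec:stacks} contains the comparison principle, the gradient bound and the bound on the range of dependence. Section \ref{sec:rec} introduces the recursion, and Section \ref{sec:da} proves a diffusion approximation for it. Theorems \ref{RK} and \ref{main} are proved in Sections \ref{sec:RK} and \ref{sec:fin}. The proof of the gradient bound is in the Appendix.

\subsection{Notation}
From now on $0<\kappa<1/4$ and $H$ is large. Constants $c,C$ do not depend on $H$.
\begin{itemize}
\item[-] We put $\lambda=\log H$, $R=\lceil H^2\rceil$, $\beta(h)=W'(h)$ and $\delta(h)=\sqrt{\lambda\beta(h)}$.
\item[-] An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(H^{-100})$.
\item[-] We put $\Psi(h)=\int_0^he^{2W}$, $\Theta(h)=\int_0^he^{4W}$ and $Z(h)=\int_0^h\Psi'/(2\sqrt\Theta)$. As $h\to\infty$,
\[
\Psi\sim e^{2W}/(2\beta),\quad \Theta\sim e^{4W}/(4\beta),\quad Z'\sim\sqrt\beta,\quad Z(h)\sim\sqrt{c_0}\,h^{(1+\kappa)/2}.
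\]
\item[-] A height $h$ is \emph{high} if $h^\kappa\ge c_*\lambda$. The constant $c_*>0$ is arbitrary, so estimates for high heights also apply to heights comparable to them. Since $\kappa<1/4$, uniformly over high $h$ as $H\to\infty$,
\begin{equation}\label{high}
\lambda^4/h\to0,\qquad\lambda\delta(h)\to0,\qquad\lambda^2h^\kappa\beta(h)\to0.
\end{equation}
\end{itemize}

\section{Stacks and regularity of the local times}\label{sec:stacks}

\subsection{Construction}
It is convenient to confine the walk. A step from $\pm R$ to $\pm(R+1)$ adds two to the local time there and is followed by a return to $\pm R$. The confined walk is symmetric in law, and it agrees with \eqref{model} until it leaves $[-R,R]$. We work with it from now on. It a.s.\ visits every site of $[-R,R]$ infinitely often. Indeed, if $x$ were visited infinitely often and a neighbor were not, the probability of stepping to that neighbor would stay bounded below.

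Let $U(x,n)$ be i.i.d.\ uniform on $[0,1]$. At its $n$-th visit to $x$ the walk steps right if and only if $U(x,n)$ is at most the probability of a right step in \eqref{model}. We call this step $s(x,n)\in\{\pm1\}$ the \emph{letter} $(x,n)$. Each visit to $\pm(R+1)$ is given the two letters $\pm1,\mp1$.

Let $r_x(n)$ and $l_x(n)$ count the letters $+1$ and $-1$ among the first $n$ at $x$, and put $\eta_x=r_x-l_x$. Crossings of an edge alternate in direction. Hence at time $t=\tau(x,n)$,
\begin{equation}\label{glue}
\begin{split}
\ell_t(x+1)&=\min\{m\ge0:l_{x+1}(m)=r_x(n-1)+\ind{x<0}\},\\
\ell_t(x-1)&=\min\{m\ge0:r_{x-1}(m)=l_x(n-1)+\ind{x>0}\}.
\end{split}
\end{equation}
The first line also holds for $x>X_t$, with $\ell_t(x)$ in place of $n-1$. So the profile at time $\tau(x,n)$ on an interval $[x,y]$ is determined by the letters lying under it. For the same reason, at all times
\begin{equation}\label{grad}
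\ell_t(x+1)-\ell_t(x)=\eta_x(\ell_t(x))+\eta_{x+1}(\ell_t(x+1))+O(1).
\end{equation}

We use Azuma's inequality in the following form. Suppose that a martingale starts at $0$ and changes by at most $c(x,n)$ when the letter $(x,n)$ is produced, where the $c(x,n)$ are deterministic. Then its absolute value ever exceeds $u$ with probability at most $2\exp(-u^2/(2\sum c(x,n)^2))$. In particular, any family of polynomially many such martingales obeys the bounds $C(\lambda\sum c(x,n)^2)^{1/2}$ w.o.p.

\subsection{Comparison principle and gradient bound}

\begin{lemma}\label{comp}
Let $X^\circ$ use the same $U$ and the same rule as $X$, except that the first $n_1$ letters at each site of $[-R,R]$ are prescribed. Then $|\eta_x(n)-\eta^\circ_x(n)|\le2n_1$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
We show that $(-1)^x(\eta_x(n)-\eta^\circ_x(n))\le2n_1$. Exchanging the two walks then gives the other bound. Let $(x,n)$ be the first letter produced by $X$ which violates this inequality, so that $n>n_1$. Suppose that $x$ is even; the odd case is the mirror image. Then $s(x,n)=1$, $s^\circ(x,n)=-1$, and
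\[
r_x(n-1)=r^\circ_x(n-1)+n_1,\qquad l_x(n-1)=l_x^\circ(n-1)-n_1.
\]
For the letters that $X$ has already produced at $x\pm1$ we have $l^\circ_{x+1}(m)\ge l_{x+1}(m)-n_1$ and $r^\circ_{x-1}(m)\le r_{x-1}(m)+n_1$. By \eqref{glue}, at the respective $n$-th visits to $x$,
\[
\ell^\circ(x+1)\le\ell(x+1),\qquad\ell^\circ(x-1)\ge\ell(x-1).
\]
So a right step is at least as likely for $X^\circ$ as for $X$. Both walks use $U(x,n)$, which is a contradiction.
\end{proof}

Let $\zeta$ be the first time at which some local time reaches $H^6$.

\begin{prop}\label{reg}
There is a constant $C_1$ such that, with $b(n)=C_1\sqrt{\lambda/\beta(n\vee\lambda^4)}$, the following hold w.o.p.
\begin{enumerate}
\item[(i)] $|\ell_t(x\pm1)-\ell_t(x)|\le b(\ell_t(x))$ for all $x$ and all $t\le\zeta$.
\item[(ii)] Among the letters with $n>\lambda^4$ produced before $\zeta$, no $C_1\lambda$ consecutive letters at a site are equal.
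\end{enumerate}
\end{prop}

The proof is given in the Appendix. Since $Rb(H^j)=o(H^j)$ for $j=5,6$, part (i) has two consequences. All letters with $n\le H^5$ are produced before $\zeta$. Also, all local times are below $H^5$ at the times $\tau(x,h)$ with $h\le H^2$.

\subsection{Range of dependence}
Let $\hat U$ be an independent copy of $U$.

\begin{lemma}\label{local}
Let $h\le H^2$ be high and let $y\in\Z$. Let $X'$ be the walk obtained by replacing $U(x,n)$ with $\hat U(x,n)$ whenever $x>y$ and $n>h$. There is a constant $C_2$ such that w.o.p.\ $s(x,n)=s'(x,n)$ whenever $n\le H^5$ and $y-x\ge C_2\lambda(n\vee h)^\kappa$.
\end{lemma}

\begin{proof}
Write $(z,m)\prec(x,n)$ if $(z,m)$ is produced before $(x,n)$ in both walks. Call $(x,n)$ \emph{low} if $n\le h/2$, and a \emph{discrepancy} if $s(x,n)\ne s'(x,n)$. Call it \emph{admissible} if the following two conditions hold:
\begin{itemize}
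\item[-] in each walk the $n$-th visit to $x$ occurs before $\zeta$, and (i) and (ii) of Proposition \ref{reg} hold up to that visit;
\item[-] there is no low discrepancy $(z,m)\prec(x,n)$.
\end{itemize}
Let $q(x,n)$ be the probability that $(x,n)$ is an admissible discrepancy.

Suppose that $U(x,n)$ is not replaced, and let $p,p'$ be the probabilities of a right step at $(x,n)$ in the two walks. The two paths up to their $n$-th visits to $x$ do not depend on $U(x,n)$. Hence
\[
q(x,n)=\E\big[|p-p'|;\ (x,n)\text{ is admissible}\big].
\]
On this event let $d$ be the number of discrepancies $(z,m)\prec(x,n)$ with $|z-x|\le1$. They are all admissible, and they satisfy $h/2<m\le n+b(n)$. If $d=0$, then $p=p'$ by \eqref{glue}. If $n>h/2$, then \eqref{glue} and (ii) show that the local times at $x\pm1$ in the two walks differ by at most $C\lambda d$. Therefore, for $n>h/2$,
\begin{equation}\label{qrec}
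q(x,n)\le C\lambda\beta(n)\sum_{|z-x|\le1}\ \sum_{h/2<m\le n+b(n)}q(z,m).
\end{equation}
For low letters the same bound holds with $1$ in place of $C\lambda\beta(n)$.

Let $\pi(x,n)=2^{-(y-x)_+}e^{K\lambda(W(n)-W(h))}$. The function $W$ is concave, and $\lambda\beta(n)b(n)\to0$ by \eqref{high}. So for a large constant $K$, the right side of \eqref{qrec} with $\pi$ in place of $q$ is at most $\pi(x,n)/2$. At the replaced letters $q\le1\le\pi$. Considering the maximum of $q/\pi$ over $h/2<n\le H^6$, we conclude that $q\le\pi$ for all letters that are not low.

For low letters this gives $q\le H^{-200}$ if $K$ is large, because $h/2+b(h)\le2h/3$. If Proposition \ref{reg} holds for both walks and there is a low discrepancy, then a $\prec$-minimal one is admissible. So w.o.p.\ there is no low discrepancy, and then all discrepancies with $n\le H^5$ are admissible. The lemma follows from $q\le\pi$ and a union bound.
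\end{proof}

\section{A recursion for weighted crossings}\label{sec:rec}

Give the edge $\{x,x+1\}$ the resistance
\[
\omega_x(t)=\exp\big(W(\ell_t(x))+W(\ell_t(x+1))\big).
\]
A crossing of this edge during the step $t\to t+1$ has weight $\omega_x(t)$. Let $T^+_x(t)$ and $T^-_x(t)$ be the total weights of its right and left crossings up to time $t$. By \eqref{model},
\[
M_x=T_x^+-T_{x-1}^-
\]
is a martingale in $t$. It moves only at steps from $x$, and each such step adds $\omega_{x-1}\omega_x$ to its predictable bracket $\langle M_x\rangle$.

Let $I_x(t)$ be the sum of the increments of $\omega_x$ caused by visits to $x+1$, where $\omega_x=1$ before time $0$. Between a right crossing and the next left crossing, only such visits change $\omega_x$. Hence $T^-_x=T^+_x+I_x+\ind{x<0}$ whenever $X_t\le x$. With $V_x=2T_x^-$ we obtain the exact recursion
\begin{equation}\label{rec}
V_x=V_{x-1}+2M_x+2I_x+2\cdot\ind{x<0},\qquad X_t<x<R.
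\end{equation}
We will study the variables $Z_x=Z(\Psi^{-1}(V_x))$.

\begin{lemma}\label{ident}
W.o.p., whenever $t\le\zeta$, $|x|<R$ and $h=\ell_t(x)$ is high, we have, with $\delta=\delta(h)$,
\[
V_x=\Psi(h)(1+O(\delta)),\qquad2I_x=\Psi'(h)(1+O(\delta)),\qquad\langle M_x\rangle=\Theta(h)(1+O(\delta)).
\]
In particular $Z_x=Z(h)+O(\sqrt\lambda)$.
\end{lemma}

\begin{proof}
By Proposition \ref{reg}, the visits with index at most $h/2$ contribute a fraction of each quantity smaller than any power of $1/h$. At a visit to $x$ or $x+1$ with index $k>h/2$, the values of $W$ at the neighboring sites are $W(k)+O(\delta)$. Also $W(\ell_t(x+1))=W(h)+O(\delta)$. This proves the last two estimates. It also shows that, up to a factor $1+O(\delta)$,
\[
V_x=\sum_{h/2<k\le\ell_t(x+1)}e^{2W(k)}\big(1-s(x+1,k)\big).
\]
Each of these letters has conditional mean $O(\delta)$. By Azuma's inequality the centered letters contribute $O(e^{2W(h)}\sqrt{\lambda/\beta(h)})=O(\delta\Psi(h))$.
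\end{proof}

Since $V_x$ increases with $t$, the lemma also bounds $Z_x$ from above when $\ell_t(x)$ is not high. Thus w.o.p.
\begin{equation}\label{close}
|Z_x-Z(\ell_t(x))|+|Z_x-Z_{x-1}|\le\lambda^C\qquad\text{for all }t\le\zeta,\ |x|<R-1.
\end{equation}

For an integer $u$, let $M^u_x$ be the part of $M_x$ coming from steps made while $\ell(x)>u/2$ and $\ell(x-1),\ell(x),\ell(x+1)\le u$. It is a martingale, and its increment at the letter $(x,n)$ is at most $e^{W(n)+W(u)}$. Let $h$ be high, $\beta=\beta(h)$ and $u=\lceil h+1/\beta\rceil$. The sum of the squares of these bounds is then $O(\beta\Psi(h)^2)$. As long as the three local times are at most $u$,
\begin{equation}\label{trunc}
|M_x-M^u_x|\le\beta^{10}\Psi(h),\qquad\langle M_x\rangle-\langle M^u_x\rangle\le\beta^{10}\Psi(h)^2.
\end{equation}

\begin{lemma}\label{modulus}
There is $c_1>0$ such that w.o.p.\ the following holds for all $t\le\zeta$ and all $x,x'\in(X_t,R-1)$. If $h=\ell_t(x)\le H^5$ is high and $|x'-x|\le c_1/(\lambda\beta(h))$, then
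\[
|\ell_t(x')-h|\le C\sqrt{\lambda|x'-x|/\beta(h)}.
\]
\end{lemma}

\begin{proof}
Let $\beta$ and $u$ be as above. We use induction on $k=|x'-x|$, and take $c_1$ so small that the claimed bound is at most $1/(2\beta)$. By the induction hypothesis and Proposition \ref{reg}, the local times between $x$ and $x'$, and at the adjacent sites, are within $1/\beta$ of $h$. Azuma's inequality bounds the sum of the $M^u_z$ over $k$ consecutive sites by $C\sqrt{\lambda k\beta}\,\Psi(h)$. By \eqref{rec}, \eqref{trunc} and Lemma \ref{ident},
\[
V_{x'}/V_x=1+O(\sqrt{\lambda k\beta}+k\beta)=1+O(\sqrt{\lambda k\beta}).
\]
Lemma \ref{ident} converts this into the claim.
\end{proof}

\section{Diffusion approximation}\label{sec:da}

By Lemma \ref{ident}, the recursion \eqref{rec} resembles a diffusion with drift $\Psi'(h)$ and variance $4\Theta(h)$ at $V=\Psi(h)$. We have
\[
\frac{dZ}{dV}=\frac1{2\sqrt\Theta},\qquad\frac{d^2Z}{dV^2}=-\frac{\Psi'}{4\Theta^{3/2}}.
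\]
So in the coordinate $Z$ this diffusion is exactly a standard Brownian motion. Two profiles share the noise lying under the lower one. This leads to the generator
\[
\cL f=\frac12\sum_{i,j}\chi(z_i,z_j)\,\partial_i\partial_jf,\qquad\chi(Z(h),Z(h'))=\left(\frac{\Theta(h\wedge h')}{\Theta(h\vee h')}\right)^{1/2}.
\]

\begin{prop}\label{da}
Fix $A\ge2$ and $m\in\{1,2\}$. There is a constant $C_3$ with the following property. Let $h\le H^2$ be high, $\beta=\beta(h)$ and $\rho=\lceil C_3\lambda h^\kappa\rceil$. For $i\le m$ let $\tau_i=\tau(x_i,h_i)$, where $|x_i|\le R/2$ and $h_i\le H^2$. Write $\bZ_y=(Z_y(\tau_i))_{i\le m}$, and let $\max x_i+6\rho\le y\le R/2$.

Suppose that the derivatives of $f$ of orders $1$ to $4$ are bounded by $1$ and vanish outside $[Z(h/A),Z(Ah)]^m$. Put
\[
|f|_*(z)=\max_{1\le j\le4}\ \beta^{-(j-1)/2}\sup_{|z'-z|\le\beta^{-1/2}}|\nabla^jf(z')|.
\]
Let $\Phi$, with $|\Phi|\le1$, be a function of the letters $s(x,n)$ with $x\le y-5\rho$ and $n\le Ah$. Then
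\[
\Big|\E\big[\Phi\,\big(f(\bZ_y)-f(\bZ_{y-1})-\cL f(\bZ_{y-1})\big)\big]\Big|\le C\lambda Z(h)^{-1-\alpha}\,\E|f|_*(\bZ_{y-1})+H^{-10}.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Measurability.} Put $y_j=y-1-j\rho$ for $0\le j\le4$. Let $\cG_j$ be generated by $\hat U$ and by the $U(x,n)$ with $x\le y_j$ or $n\le h/(4A)$. Let $X^{(j)}$ be the walk $X'$ of Lemma \ref{local} with parameters $y_j$ and $h/(4A)$. It is $\cG_j$-measurable.

Suppose that $\ell_{\tau_i}(y_{j+1})\le3Ah$. By Proposition \ref{reg},
\[
\ell_{\tau_i}(x)^\kappa\le(4Ah)^\kappa+C\delta(h)(y_{j+1}+1-x),\qquad x_i\le x\le y_{j+1}+1.
\]
Since $\lambda\delta(h)\to0$, for large $C_3$ Lemma \ref{local} applies to all letters under this part of the profile. These letters determine $\ell_{\tau_i}(y_{j+1})$ and $V_{y_{j+1}}(\tau_i)$. So w.o.p.\ both quantities are the same for $X$ and $X^{(j)}$, provided that the first is at most $3Ah$ for one of the two walks. Likewise, w.o.p.\ $\Phi$ is the same for $X$ and $X^{(3)}$.

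Below we replace $\Phi$ and $k_i=\ell_{\tau_i}(y_4)$ by their values for $X^{(3)}$. We replace $V_{y_{j+1}}(\tau_i)$, $j=0,1,2$, by its value for $X^{(j)}$, clipped to $[\Psi(k_i)/2,2\Psi(k_i)]$. All expressions below are $O(H^{20})$. So these replacements, and the other exceptional events, cost less than $H^{-10}$.

\emph{Step 2. Normalization.} By \eqref{high}, $\lambda\rho\beta\to0$, so Lemma \ref{modulus} applies on $[y_4-1,y+1]$. It shows that the quantity to be estimated vanishes unless $k_i\in[h/(2A),2Ah]$ for all $i$. We restrict to this $\cG_3$-measurable event. Put $v_i=\Psi(k_i)$, $u_i=\lceil k_i+1/\beta(k_i)\rceil$, and define vectors $w_x,\mu_x\in\R^m$ by
\[
w^i_x=V_x(\tau_i)/v_i,\qquad\mu^i_x=2M^{u_i}_x(\tau_i)/v_i.
\]
Throughout the window, $w^i_x=1+o(1)$ and the local times at time $\tau_i$ are below $u_i$.

Write $f(\bZ_x)=F(w_x)$. Let $\fm$ be defined as $|f|_*((Z(k_i))_i)$, but with the radius $\beta^{-1/2}$ halved. Then $\fm$ is $\cG_3$-measurable and $\fm\le|f|_*(\bZ_{y-1})$. We have $V^jd^jZ/dV^j=O(\beta^{-1/2})$ for $1\le j\le4$. So the derivatives of $F$ of orders $1$ to $4$ are $O(\fm\beta^{-1/2})$ at all points used below. Define
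\[
d^i(w)=\frac{\Psi'(\Psi^{-1}(v_iw^i))}{v_i},\qquad q^{ij}(w)=\frac{4\Theta(\Psi^{-1}(v_iw^i\wedge v_jw^j))}{v_iv_j}.
\]
These functions and their Lipschitz constants are $O(\beta)$, and $\cL f=\nabla F\cdot d+\frac12\nabla^2F:q$. By \eqref{rec}, \eqref{trunc} and Lemma \ref{ident},
\begin{equation}\label{incr}
w_x-w_{x-1}=\mu_x+d(w_{x-1})+O(\beta\delta(h)),\qquad\langle\mu_x\rangle=q(w_{x-1})+O(\beta\delta(h)).
\end{equation}
Here $\langle\mu_x\rangle$ is the matrix of predictable brackets.

Since $u_i/2\ge h/(4A)$, the variables $U(x,n)$ driving $\mu_x$ are independent of $\cG_j$ when $x>y_j$. So for $j\le3$ and $x>y_j$, the vector $\mu_x$ is the final value of a bounded martingale in the filtration of the walk enlarged by $\cG_j$. Put $\eps=\sqrt{\rho\beta}$, so that $\delta(h)\le\eps\to0$, and let
\[
\Xi=\eps+\max_{y_3<x\le y}|\mu_{y_3+1}+\dots+\mu_x|.
\]
By Azuma's inequality, a sum of $k$ consecutive $\mu_x$ has conditional $p$-th moment $O((k\beta)^{p/2})$. By the maximal inequality of \cite{M76}, such a bound with $p>2$ passes to the maximal partial sum. So for each $p$,
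\begin{equation}\label{mom}
\E[|\mu_y|^p\mid\cG_3]\le C\beta^{p/2},\qquad\E[\Xi^p\mid\cG_3]\le C\eps^p.
\end{equation}

\emph{Step 3. Expansion.} Write $\bar w=w_{y_3}$. By \eqref{incr}, $w_x=\bar w+O(\Xi)$ on $[y_3,y]$. Taylor's formula gives
\begin{multline}\label{T1}
f(\bZ_y)-f(\bZ_{y-1})-\cL f(\bZ_{y-1})\\
=\nabla F(w_{y_0})\cdot\mu_y+\tfrac12\nabla^2F(\bar w):\big(\mu_y\otimes\mu_y-\langle\mu_y\rangle\big)+O\big(\fm\beta^{-1/2}\,\Xi\,(|\mu_y|^2+\beta)\big).
\end{multline}
The second term has mean zero given $\cG_2$. In the first term the coefficient is not measurable, so we expand it further. Let $S_j=\sum_{y_j<x\le y_{j-1}}\mu_x$. By \eqref{incr}, for $j=1,2$,
\[
w_{y_{j-1}}-w_{y_j}=S_j+\rho\,d(\bar w)+O(\eps^2\Xi),\qquad\langle S_1\rangle=\rho\,q(\bar w)+O(\eps^2\Xi).
\]
Expanding $\nabla F$ around $w_{y_1}$, and then $\nabla^2F$ around $w_{y_2}$, we get
\begin{align*}
\nabla F(w_{y_0})={}&\nabla F(w_{y_1})+\nabla^2F(w_{y_2})\big(S_1+\rho\,d(\bar w)\big)+\nabla^3F(\bar w):(S_2\otimes S_1)\\
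&+\tfrac12\nabla^3F(\bar w):\big(S_1\otimes S_1-\langle S_1\rangle+\rho\,q(\bar w)\big)+O(\fm\beta^{-1/2}\Xi^3).
\end{align*}
Martingales attached to disjoint sets of sites never jump at the same step, so their product is a martingale. Multiply the four explicit terms by $\Phi\mu_y$ and condition on $\cG_0$, $\cG_1$, $\cG_2$ and $\cG_2$ respectively. By Step 1 the coefficients are measurable, so all four products have mean zero.

\emph{Step 4.} By \eqref{mom}, the two remainders contribute at most $C(\beta^{1/2}\eps+\eps^3)\,\E\fm$. Now $Z(h)^{-1-\alpha}\asymp h^{(3\kappa-2)/2}$ and $\beta^{1/2}\eps\asymp\sqrt\lambda\,h^{(3\kappa-2)/2}$. Since $\lambda\le Ch^\kappa$ and $\kappa<1/4$,
\[
\eps^3\le C\lambda h^{(7\kappa-3)/2}\le C\lambda h^{(3\kappa-2)/2}.\qedhere
\]
\end{proof}

\section{The boundary and the proof of Theorem \ref{RK}}\label{sec:RK}

Proposition \ref{da} gives no information at heights that are not high. We first show that a profile spends little time near zero before it dies out.

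\begin{lemma}\label{zero}
Fix $A>0$. Let $\tau=\tau(x_0,k_0)$ with $|x_0|\le AN$ and $k_0\le H^2$. There is $C=C(A)$ such that for each $\eps\in(0,1)$,
\[
\E\,\#\{y\in[x_0,AN]:\ \ell_\tau(y)\ge1,\ Z_y(\tau)\le\eps\sqrt N\}\le C\eps N+o(N).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Define $h_0$ by $W(h_0)=\lambda/100$, and put
\[
z_0=Z(h_0),\qquad e(z)=\exp\Big(-\frac\lambda{100}\Big(\frac{z_0}z\Big)^\alpha\Big).
\]
Let $g:[0,\infty)\to[0,3]$ be smooth and nondecreasing on $[0,1]$, with $g(0)=1$, $g'=1/\eps$ on $[0,\eps]$, $g'\ge-4$ everywhere, and $g=0$ on $[2,\infty)$. Define $f$ by $f(0)=0$ and $f'(z)=e(z)g(z/\sqrt N)$. Then $0\le f\le6\sqrt N$.

Split $f'$ with a dyadic partition of unity. Choose $c_*$ so small that $e(z)\le H^{-60}$ unless $Z^{-1}(z/4)$ is high. The pieces at lower heights are then negligible. To each other piece we apply Proposition \ref{da} with $\Phi=1$.

At a high height $h$ with $z=Z(h)$, we have $\beta(h)^{-1/2}(\log e)'(z)=O(\lambda h^{-\kappa})=O(1)$, and similarly for higher derivatives. So the norms $|\cdot|_*(z)$ of the pieces are $O(e(z))$. Sum over the pieces and over $x_0+C\lambda H^\kappa\le y\le AN$. This gives
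\[
\sum_y\E\Big[\tfrac12f''(Z_y)-C\lambda Z_y^{-1-\alpha}e(Z_y)\ind{Z_y\le3\sqrt N}\Big]\le6\sqrt N+1.
\]
Now $e'(z)=\frac\alpha{100}z_0^\alpha\lambda z^{-1-\alpha}e(z)$ and $z_0\to\infty$. So for $z\le\sqrt N$ the error term is at most $e'(z)/4$. For $z>\sqrt N$ the whole bracket is at least $-C/\sqrt N$. Hence
\[
\sum_y\E\Big[e'(Z_y)\ind{Z_y\le\sqrt N}+\frac{e(Z_y)}{\eps\sqrt N}\ind{Z_y\le\eps\sqrt N}\Big]\le C\sqrt N.
\]
Let $z_1=z_0\lambda^{1/\alpha}$. Then $e\ge1/2$ on $[z_1,\infty)$ and $e'\ge H^{-1/50}$ on $[z_0,z_1]$. Counting only the sites $y$ in the above sum, we obtain
\begin{equation}\label{occ}
\E\,\#\{y:z_1\le Z_y\le\eps\sqrt N\}\le C\eps N,\qquad\E\,\#\{y:z_0\le Z_y\le z_1\}\le CH^{1/50}\sqrt N.
\end{equation}
The omitted sites number $o(N)$.

\emph{Step 2.} We claim that w.o.p.\ there are no $k=\lceil H^{1/5}\rceil$ consecutive sites in $(x_0,AN]$ on which $1\le\ell_\tau\le2h_0$. On such an interval all resistances are at most $e^{2W(2h_0)}\le H^{1/25}$. So $V_x\le4h_0H^{1/25}$ there, while $I_x\ge e^a-1$. Summing \eqref{rec} over the interior of the interval gives $\sum M_x\le-ck$. On the other hand, apply Azuma's inequality to the steps made while the local times involved are at most $2h_0$. It gives $|\sum M_x|\le C\sqrt{\lambda kh_0}\,H^{1/25}=o(k)$ w.o.p. This proves the claim.

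Suppose that $\ell_\tau(y)\ge1$, $Z_y<z_0$ and $y>x_0+k$. All sites of $[x_0,y]$ have been visited. So by the claim, some site in $[y-k,y]$ has local time above $2h_0$. By Proposition \ref{reg} and Lemma \ref{ident}, some site $y'$ in $[y-k,y]$ then has $Z_{y'}\in[z_0,z_1]$. By \eqref{occ}, the expected number of such $y$ is at most $CkH^{1/50}\sqrt N+o(N)=o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RK}]
Put $Y^H_p(y)=Z_{[yN]}(\tau_p)/\sqrt N$. By \eqref{close} it is enough to consider these curves. For a single curve we also allow $z=0$, which stands for the first visit to $[xN]$.

\emph{Step 1. Tightness and the martingale problem.} Let $f$ be smooth. We assume either that $f$ depends on one curve and $f'$ has compact support in $(0,\infty)$, or that $f$ depends on two curves and has compact support in $(0,\infty)^2$ away from the diagonal. Apply Proposition \ref{da} to a multiple of $\sqrt Nf(\cdot/\sqrt N)$, with $h=H$ and $A$ large. Off the diagonal $\chi$ tends to $0$.

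Let $\mathcal H_y$ be generated by the letters with $x\le y-5\rho$ and $n\le AH$, and put $\xi_y=\E[f(\bZ_y/\sqrt N)\mid\mathcal H_y]$. The proposition gives
\[
\E[\xi_y-\xi_{y-1}\mid\mathcal H_{y-1}]=\frac1{2N}\E\big[\Delta f(\bZ_{y-1}/\sqrt N)\mid\mathcal H_{y-1}\big]+\gamma_y,\qquad\E|\gamma_y|=o(1/N).
\]
Stop at the first $y$ such that one of the profiles exceeds $AH/2$ at $y-5\rho$. Up to this stopping time, $\bZ_{y-6\rho}$ is $\mathcal H_y$-measurable. By \eqref{close}, w.o.p.\ it differs from $\bZ_y$ by $O(\rho\lambda^C)=o(\sqrt N)$. So $\xi_y-f(\bZ_y/\sqrt N)\to0$ uniformly in probability, and the same holds with $\Delta f$ in place of $f$.

Thus $f$ of the stopped curves is the sum of a martingale, a uniformly Lipschitz process and a term tending to zero. By \cite[Chapter 3, Theorems 9.1 and 9.4]{EK86} the stopped curves are tight. Their limit points $Y_p$ are continuous by \eqref{close}. Up to the stopping time, $f(Y)-\frac12\int\Delta f(Y)$ is a martingale in the joint filtration.

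Approximate the identity by convex functions which vanish near $0$. This yields
\[
Y_p=z+B_p+\mathcal K_p,
\]
where $B_p$ is a continuous local martingale with bracket $\int\ind{Y_p>0}$, and $\mathcal K_p$ is nondecreasing and grows only when $Y_p=0$. By Skorokhod's lemma, $Y_p$ is unlikely to reach a large level in bounded time. So we may let $A\to\infty$ and remove the stopping. The functions of two variables show that $\langle B_p,B_{p'}\rangle$ is constant on every interval where $Y_p\ne Y_{p'}$.

\emph{Step 2. Reflection.} If $x<0$, all sites between $[xN]$ and $0$ are visited by time $\tau_p$. By Lemma \ref{zero}, the zeros of $Y_p$ in $[x,0]$ have Lebesgue measure zero. So $Y_p$ is a reflected Brownian motion there.

\emph{Step 3. Absorption.} For distinct sites $j,j'$ and all $h,h'\ge1$,
\begin{equation}\label{dual}
\{\ell_{\tau(j,h)}(j')\ge h'\}=\{\tau(j',h')<\tau(j,h)\}=\{\ell_{\tau(j',h')}(j)<h\}.
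\end{equation}
Let $p=(x,z)$ and $p'=(y,z')$ with $0\le x<y$ and $z'\ge0$. Apply Step 2 to $-X$ to compute the probability of the last event. With $B$ a standard Brownian motion,
\begin{equation}\label{range}
\P(\tau_{p'}<\tau_p)\to\P(|z'+B(y-x)|<z).
\end{equation}
Letting $z'\downarrow0$ gives $\P(Y_p(y)>0)=\P(|B(y-x)|<z)$. This is the probability that $Y_p$ has no zero in $[x,y]$. So $Y_p$ is absorbed at $0$.

Now let $x<0$. Profiles at different times are ordered, and so are their limits. On the event $\{q-\eps\le Y_p(0)<q\}$, the process $Y_{(0,q)}-Y_p$ is nonnegative on $[0,\infty)$ and starts at a value at most $\eps$. It is a local martingale minus $\mathcal K_p-\mathcal K_p(0)$. So on this event $\mathcal K_p(\infty)-\mathcal K_p(0)$ has conditional mean at most $\eps$. Sum over $q\in\{\eps,2\eps,\dots\}$ and let $\eps\to0$. It follows that $\mathcal K_p$ is constant on $[0,\infty)$, so $Y_p$ is absorbed there too.

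\emph{Step 4. Coalescence.} Two curves are a.s.\ distinct when the later one starts, and this fixes their order. Both $Y_p^2-Y_{p'}^2$ on $y\le0$ and $Y_p-Y_{p'}$ on $y\ge0$ are local martingales of constant sign. So the curves stay together once they meet. Stop each $B_p$ when its curve is absorbed or meets a curve listed earlier, and continue it with an independent Brownian motion. By L\'evy's theorem these processes are independent Brownian motions. This identifies the limit.

\emph{Step 5. Removing the confinement.} By \eqref{range} with $z'=0$ and symmetry, the range of the walk at time $\tau_{(0,z)}$ is $O(N)$ in probability. By Step 1 and symmetry, its maximal local time is $O(H)$ in probability. For any $p$, the variable $\ell_{\tau_p}(0)/H$ is tight, so the same bounds hold at time $\tau_p$. Since $N=o(R)$, the confined and the original walks agree up to $\tau_p$ with probability tending to $1$.
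\end{proof}

\section{Merging of curves and the proof of Theorem \ref{main}}\label{sec:fin}

Theorem \ref{RK} does not by itself exclude long excursions which leave very little local time. The next result does.

\begin{prop}\label{merge}
Let $p=(x,z)$, $p'=(x',z')$ and $x\vee x'<y_1<y_2$. Then
\[
\lim_{\eta\to0}\limsup_{H\to\infty}\P\Big(X\text{ visits }[y_2N]\text{ between }\tau_p\text{ and }\tau_{p'},\ \ \sup_{[y_1,y_2]}|Y^H_p-Y^H_{p'}|\le\eta\Big)=0.
\]
\end{prop}

\begin{proof}
On this event the later profile is positive on $[y_1N,y_2N]$. By Lemma \ref{zero}, outside probability $C\eps+o(1)$ its rescaled curve exceeds $\eps$ somewhere in $[y_1,y_2]$. By tightness, outside a further probability $\eps$ and for small $\eta$, both curves then stay in a fixed compact set $Q\subset(0,\infty)$ on one of finitely many fixed subintervals $J$. So it suffices to bound by $C\eta+o(1)$ the probability that the event occurs and both curves stay in $Q$ on a given $J$. Here $C$ may depend on $Q$ and $J$.

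\emph{Step 1. Occupation bounds.} Put $\beta=\beta(H)$ and $D_y=\beta|\ell_{\tau_p}(y)-\ell_{\tau_{p'}}(y)|$. Let $g\ge0$ be smooth, compactly supported in $(0,\infty)$ and equal to $1$ on $Q$. Let $\psi\ge0$ be smooth, even, compactly supported and equal to $1$ on a large interval. Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and
\[
\varphi''(u)=\sqrt\beta\,\psi(\sqrt\beta\,u)+\frac1{\eta\sqrt N}\psi\Big(\frac u{\eta\sqrt N}\Big).
\]
Take $f(z,z')=g(z/\sqrt N)g(z'/\sqrt N)\varphi(z-z')$. Then $|f|\le C\sqrt N$, $|f|_*\le C$ and
\[
\cL f=g(z/\sqrt N)\,g(z'/\sqrt N)\,(1-\chi(z,z'))\,\varphi''(z-z')+O(N^{-1/2}).
\]
By Proposition \ref{da}, the expected sum of the main term over $y\in NJ$ is $O(\sqrt N)$.

Consider the sites at which both curves lie in $Q$ and $D_y\ge\lambda^{-3}$. There Lemma \ref{ident} gives $\sqrt\beta\,|Z_y(\tau_p)-Z_y(\tau_{p'})|\asymp D_y$, and so $1-\chi\asymp D_y\wedge1$. Summing over these sites only, we get
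\begin{equation}\label{tanaka}
\begin{split}
&\E\sum_yD_y\ind{\lambda^{-3}\le D_y\le1}\le C\sqrt{N/\beta}\le CNH^{-\kappa},\\
&\E\,\#\{y:D_y\ge1/2,\ |Z_y(\tau_p)-Z_y(\tau_{p'})|\le\eta\sqrt N\}\le C\eta N+o(N).
\end{split}
\end{equation}

\emph{Step 2. Crossing a block takes time.} Cut $NJ$ into blocks of $k=\lfloor c/(\lambda\beta)\rfloor$ sites. If $c$ is small, Lemma \ref{modulus} shows that $D_y$ varies by at most $1/4$ on each block. So either $D_y\ge1/2$ on the whole block, or $D_y\le1$ on the whole block. We claim that in the second case, w.o.p.\ on our event,
\begin{equation}\label{thick}
\sum_{y\text{ in the block}}D_y\ge ck/\lambda^2.
\end{equation}

Between $\tau_p$ and $\tau_{p'}$ the walk is at the midpoint of the block at some time $s$. It then first reaches an endpoint at a time $t\le\tau_p\vee\tau_{p'}$. During $[s,t]$ all resistances in the block are within constant factors of some number $\omega$. Let $\mathcal M$ be the increment of $\sum_xM_x$ over $[s,t]$. It is the signed sum of the weights of all crossings made in $[s,t]$.

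The crossings of one edge alternate in direction, and their weights increase. So the edge contributes its initial resistance times its net number of crossings, up to an error bounded by the growth of that resistance. The total growth of all resistances in the block is $O(\beta\omega(t-s))$. Hence
\[
|\mathcal M|\ge c\omega k-C\beta\omega(t-s).
\]
Now apply Azuma's inequality to the steps at which both adjacent resistances are at most $2^j$, with a union bound over $j$, $s$ and $t$. It gives $|\mathcal M|\le C\omega\sqrt{\lambda(t-s)}$ w.o.p. Since $\beta k\to0$, the two bounds force $t-s\ge ck^2/\lambda$. As $\sum D_y\ge\beta(t-s)$, this proves \eqref{thick}.

\emph{Step 3.} Sites with $D_y<\lambda^{-3}$ are negligible in \eqref{thick}. By the first line of \eqref{tanaka}, on our event the blocks of the second kind cover $O(\lambda^2NH^{-\kappa})=o(N)$ sites in expectation. By the second line, the other blocks cover at most $C\eta N+o(N)$ sites in expectation. Together the blocks cover all but $o(N)$ sites of $NJ$. Markov's inequality completes the proof.
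\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Step 5 in the proof of Theorem \ref{RK}, the original walk visits $0$ at least $H$ times with probability tending to $1$. So it a.s.\ visits $0$ infinitely often. As in Section \ref{sec:stacks}, it then visits every site infinitely often.

For $n=NH$ we have $N=c_0^{1/(2+\kappa)}n^{(1+\kappa)/(2+\kappa)}$. So we must show that $X^H(t)=X_{\lfloor NHt\rfloor}/N$ converges to $\fX_\kappa$.

\emph{Step 1. Inverse local times.} The number $\tau_p+1$ counts the pairs $(j,h)$ with $\tau(j,h)\le\tau_p$. Therefore, with $q=(y,u^{(1+\kappa)/2})$,
\[
\frac{\tau_p}{NH}=\int_\R\int_0^\infty\ind{\tau_q\le\tau_p}\,du\,dy+o(1)\ \text{ in probability},\qquad\mathfrak C(\ft_p)=\int_\R\int_0^\infty\ind{\ft_q\le\ft_p}\,du\,dy.
\]
For two points with different abscissae, \eqref{dual} shows that their order in time is read off the curve of the left point at the abscissa of the right point. The limit of this value has no atom in $(0,\infty)$. So by Theorem \ref{RK}, the orders among finitely many such points converge in law to those for the TSRM.

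By dominated convergence, all mixed moments of the above integrals, restricted to a bounded box, converge. The restriction can be removed because the range is $O(N)$ and the local times are $O(H)$ in probability. Hence
\begin{equation}\label{times}
(\tau_p/(NH))_p\Longrightarrow(\mathfrak C(\ft_p))_p
\end{equation}
in the sense of finite dimensional distributions.

\emph{Step 2. Tightness.} Let $P_\infty\subset\R\times(0,\infty)$ be a countable dense set of points with distinct nonzero abscissae, symmetric under $x\mapsto-x$. The times $\ft_p$, $p\in P_\infty$, are dense in $[0,\infty)$. Indeed, for $s<t$ the region between the graphs of $\fL(s,\cdot)$ and $\fL(t,\cdot)$ has nonempty interior.

Fix $T,\eps>0$. By \eqref{range} with $z'=0$, there is a point $p_0=(0,z_0)$ such that, with probability at least $1-\eps$ for large $H$, the walk stays in $[-\eps N,\eps N]$ until $\tau_{p_0}$. Choose a finite symmetric set $P$ with $p_0\in P\subset P_\infty\cup\{p_0\}$ such that the following hold with probability at least $1-\eps$:
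\begin{itemize}
\item[-] $\max_{p\in P}\mathfrak C(\ft_p)>T$;
\item[-] $\fX$ oscillates by at most $\eps$ between any two consecutive times $\ft_p\le\ft_{p'}$ with $p,p'\in P$ and $\mathfrak C(\ft_p)\le T$.
\end{itemize}
For such consecutive points $p=(x,z)$ and $p'$, the abscissae differ by at most $\eps$ and the limiting curves agree on $[x+2\eps,x+3\eps]$. The convergence in \eqref{times} is joint with that of the curves, since the moment argument may include bounded continuous functions of them. So Proposition \ref{merge} applies. Outside probability $\eps+o(1)$, the walk does not reach $[(x+3\eps)N]$ between any such pair of consecutive times $\tau_p,\tau_{p'}$. The same argument for $-X$ gives the bound on the left.

The limits in \eqref{times} are a.s.\ positive and distinct. So for small $\eta$ and large $H$, outside probability $C\eps$, the process $X^H$ oscillates by at most $C\eps$ on every subinterval of $[0,T]$ of length $\eta$. Thus $X^H$ is tight and its limit points are continuous.

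\emph{Step 3. Identification.} Let $(X^*,(t_p^*))$ be a joint limit point of $X^H$ and $(\tau_p/(NH))_{p\in P_\infty}$. Then $X^*(t^*_p)=x$ for each $p=(x,z)\in P_\infty$. By \eqref{times}, the family $(t_p^*)$ has the law of $(\mathfrak C(\ft_p))$, so it is dense. A continuous path is determined by its values on a dense set, and $\fX_\kappa(\mathfrak C(\ft_p))=x$. Hence $X^*$ has the law of $\fX_\kappa$.
\end{proof}

\appendix
\section{Proof of the gradient bound}

\begin{proof}[Proof of Proposition \ref{reg}]
Let $n_1=2\lceil\lambda^2\rceil$, and let $X^\circ$ be the walk whose first $n_1$ letters alternate at each site. In Steps 1--3 all notation refers to $X^\circ$. With $\bar n=n\vee n_1$ define the nondecreasing functions
\[
S(n)=\sqrt{\lambda\bar n^{1-\kappa}},\quad G(n)=S(n)+\lambda\bar n^\kappa,\quad E(n)=G(n)\bar n^{-\kappa/2},\quad\Gamma(n)=S(n)+E(n)\log\bar n.
\]
Since $\lambda\le\sqrt{\bar n}$ and $\kappa<1/4$, uniformly in $n$,
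\begin{equation}\label{A1}
\sqrt{\lambda G}\le E,\qquad\Gamma\le CG,\qquad\bar n^{\kappa/2}\big(G/\bar n+\beta(\bar n)\Gamma\big)\to0.
\end{equation}
Let $K$ be a large constant. The constants $C$ below do not depend on $K$, and $H$ is taken large depending on $K$. Let $\sigma$ be the first time at which some local time reaches $H^7$, or one of the bounds
\begin{equation}\label{A2}
|\ell(x+1)-\ell(x)|\le KG(\ell(x)),\qquad|\ell(x+1)-\ell(x-1)|\le K\Gamma(\ell(x))
\end{equation}
fails. At time $\sigma$ these bounds still hold with $2K$ in place of $K$.

\emph{Step 1. An approximate heat equation.} Call a letter $(x,n)$ with $|x|\le R$ and $n>n_1$ \emph{used} if it is produced at a visit before time $\sigma$. For a used letter let $\xi(x,n)$ be $s(x,n)$ minus its conditional mean, and otherwise let $\xi(x,n)=0$. By \eqref{A1} and \eqref{A2}, the conditional mean of a used letter is
\begin{equation}\label{A3}
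-\tanh\frac{W(\ell(x+1))-W(\ell(x-1))}2=-\frac{\beta(n)}2\big(\ell(x+1)-\ell(x-1)+o(E(n))\big).
\end{equation}
This is $O(K\beta(n)\Gamma(n))$.

We extend the used letters by a linear rule. Set $\bar\eta_x(n)=0$ if $n\le n_1$ or $|x|=R+1$, and write
\[
\bar g_x=\bar\eta_x+\bar\eta_{x+1},\qquad\bar D_x=\bar\eta_{x-1}+2\bar\eta_x+\bar\eta_{x+1}.
\]
For $n>n_1$ and $|x|\le R$, let $\bar\eta_x(n)-\bar\eta_x(n-1)$ equal $s(x,n)$ if this letter is used, and $-\frac12\beta(n)\bar D_x(n-1)$ otherwise. We prove by induction on $n\le2H^7$ that w.o.p., for all $x$,
\begin{equation}\label{A4}
|\bar g_x(n)|\le KG(n)/2,\qquad|\bar D_x(n)|\le K\Gamma(n)/2.
\end{equation}

Assume \eqref{A4} below level $n$. Consider an interval of levels within $O(KG(n))$ of $n$, each of which is either used at the site $z$ or smaller than $n$. By Azuma's inequality, \eqref{A3} and \eqref{A1}, the increment of $\bar\eta_z$ over this interval is at most
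\begin{equation}\label{A5}
C\sqrt{\lambda KG}+CK^2G\beta\Gamma\le C\sqrt K\,E(n).
\end{equation}
By \eqref{grad}, at a used letter $(x,n)$ we therefore have
\[
\ell(x+1)-\ell(x-1)=\bar D_x(n-1)+O(\sqrt KE(n)).
\]
Put $\phi_x=(-1)^x\bar\eta_x$, and let $\Delta$ be the discrete Laplacian with zero boundary values at $\pm(R+1)$. Then $|\bar g|=|\nabla\phi|$ and $|\bar D|=|\Delta\phi|$. Whether or not the letter is used,
\begin{equation}\label{A6}
\phi_x(n)=\big(1+\tfrac12\beta(n)\Delta\big)\phi_x(n-1)+(-1)^x\xi(x,n)+O\big(\sqrt K\beta(n)E(n)\big).
\end{equation}

\emph{Step 2. Duhamel's formula.} For $n_1<k\le n$ put
\[
P_{k,n}=\prod_{k<j\le n}\big(1+\tfrac12\beta(j)\Delta\big),\qquad t_{k,n}=\sum_{k<j\le n}\beta(j).
\]
On $\Z$ the kernel of $P_{k,n}$ is symmetric and unimodal, with maximum at most $C(1+t_{k,n})^{-1/2}$. So its gradient has $\ell^1$ norm of that order. Using odd reflection at the boundary, and splitting the product in two for the second bound, we get
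\[
\|\nabla P_{k,n}\|_{\infty\to\infty}\le C(1+t_{k,n})^{-1/2},\qquad\|\Delta P_{k,n}\|_{\infty\to\infty}\le C(1+t_{k,n})^{-1}.
\]
Hence the error terms in \eqref{A6} contribute at most $C\sqrt KE(n)n^{\kappa/2}=C\sqrt KG(n)$ to $\nabla\phi(n)$. They contribute at most $C\sqrt KE(n)\log n$ to $\Delta\phi(n)$.

For the noise, let $v=\mathbf 1_{\{x+1\}}-\mathbf 1_{\{x\}}$, restricted to $[-R,R]$. For each eigenvalue $\nu$ of $-\Delta/2$ we have $\sum_k\beta(k)\prod_{k<j\le n}(1-\beta(j)\nu)^2\le1/\nu$. Therefore
\[
\sum_k\beta(k)\|P_{k,n}v\|_2^2\le\langle v,(-\Delta/2)^{-1}v\rangle\le2.
\]
Since $\beta(k)\ge\beta(n)$, Azuma's inequality shows that w.o.p.\ the noise contributes at most $C\sqrt{\lambda/\beta(n)}\le CS(n)$ to $\nabla\phi(n)$. The same then holds for $\Delta\phi(n)$. For large $K$ this proves \eqref{A4} at level $n$.

\emph{Step 3. The walk $X^\circ$.} At time $\sigma$ apply \eqref{grad} and \eqref{A5} with $n=\ell(x)$. The left sides in \eqref{A2} equal $|\bar g_x(n)|$ and $|\bar D_x(n)|$ up to $O(\sqrt KE(n))$. So by \eqref{A4}, the bounds \eqref{A2} still hold at time $\sigma$. Thus some local time has reached $H^7$. Since $RG(H^7)=o(H^7)$, all local times then exceed $H^7/2$. Consequently, w.o.p.\ for all $x$ and all $m,n\le2H^6$,
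\[
|\eta^\circ_x(n)+\eta^\circ_{x+1}(n)|\le KG(n),\qquad|\eta^\circ_x(m)-\eta^\circ_x(n)|\le\tfrac12|m-n|+C\lambda.
\]
The second bound follows from \eqref{A3} and Azuma's inequality.

\emph{Step 4. The walk $X$.} Let $t\le\zeta$, $n=\ell_t(x)$ and $m=\ell_t(x\pm1)$. By \eqref{grad}, Lemma \ref{comp} and Step 3,
\[
|m-n|\le\tfrac12|m-n|+KG(n)+C\lambda^2.
\]
Since $\kappa<1/4$, we have $G(n)+\lambda^2\le C\sqrt{\lambda/\beta(n\vee\lambda^4)}$. This proves (i). As long as (i) holds, each letter with $n>\lambda^4$ equals $+1$ with conditional probability in $[1/3,2/3]$. A union bound gives (ii).
\end{proof}

\end{document}
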